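\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{maincor}{\sc Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{mainrmk}{\sc Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{Prescribing Ricci curvature under a pinching condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global existence theorem for the prescribed Ricci curvature equation on closed manifolds of dimension $n\ge4$. It assumes no symmetry, no K\"ahler structure and no nearby Einstein metric. In particular, suppose a metric $T$ has scalar curvature at least $n(n-1)$, and its trace-free Ricci tensor $E$ and Weyl tensor $W$ satisfy $4|E|+|W|/\sqrt2\le n-1$. Then a positive multiple of $T$ is the Ricci tensor of a metric which inherits all isometries of $T$. The bound on $E$ has the optimal order. For solutions with this invariance, products of spheres show that the bound on $W$ is asymptotically sharp.
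\end{abstract}
\maketitle

\section{Introduction}

Given a symmetric $(0,2)$-tensor field $T$ on a manifold $M$, one may ask whether $T$ is the Ricci tensor of a Riemannian metric. DeTurck \cite{DeT81} showed that this is so near any point where $T$ is invertible. On a closed manifold there are obstructions: large multiples of a positive-definite $T$ are never Ricci tensors \cite{DK,Ham84}. Following Hamilton \cite{Ham84} and DeTurck \cite{DeT85}, one therefore treats the scale of $T$ as an unknown, and looks for a metric $g$ and a constant $c>0$ with
\begin{equation}\label{PRC}
\Ric(g)=cT.
\end{equation}

In dimension at least four, the known existence theorems for \eqref{PRC} on closed manifolds are of three kinds. The K\"ahler case is covered by Yau's theorem \cite{Yau}. The inverse function theorem gives solutions when $T$ lies in a neighbourhood, of unspecified size, of a suitable Einstein metric; see \cite{Ham84,DeT85,BH} and the related results in \cite{Delanoe,Delay}. The remaining theorems assume a large isometry group. On homogeneous spaces the equation is algebraic, and has been studied extensively \cite{Pul,BP}. In cohomogeneity one, Buttsworth and Krishnan \cite{BK} treated a class of doubly warped metrics on products of spheres, building on Hamilton's analysis of rotationally symmetric metrics on $\Sph^3$. In their setting the two factors have to be scaled separately.

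In this article we solve \eqref{PRC} assuming only an explicit inequality on the curvature of $T$. Throughout, $M$ is closed and connected, $n=\dim M\ge 4$, and $T$ is a smooth metric on $M$. We write $S$, $E$ and $W$ for the scalar curvature, trace-free Ricci tensor and Weyl tensor of $T$, with $|E|^2=\sum E_{ij}^2$ and $|W|^2=\sum W_{ijkl}^2$. Let $K_{ij}$ be the sectional curvatures of $T$ in an orthonormal frame, and define a function on $M$ by
\begin{equation}\label{rho}
\rho=\max\Big\{\sum_{i\ne j}K_{ij}x_ix_j\ :\ \sum_i x_i=0,\ \sum_i x_i^2=1\Big\},
\end{equation}
where the maximum is also taken over all orthonormal frames at the given point. Thus $\rho$ is the largest eigenvalue of the curvature tensor acting on trace-free symmetric tensors. It equals $-1$ on the unit sphere. Set
\[
c_0=\max_M\Big(\rho+\tfrac52|E|\Big),\qquad
r_-=\min_M\frac{S-|E|}{n},\qquad r_+=\max_M\frac{S+|E|}{n}.
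\]

\begin{mainthm}\label{thmA}
Suppose that $c_0<r_-$. Then $r_->0$, and there are a smooth metric $g$ and a constant $c\in[r_-,r_+]$ with $\Ric(g)=cT$. The metric $g$ is invariant under every isometry of $T$. At each point, the eigenvalues of $\Ric(g)$ lie between $\frac35$ and $\frac{31}{20}$ times their mean.
\end{mainthm}

\begin{maincor}
The conclusion of Theorem \ref{thmA} holds if $T$ satisfies any one of the following conditions everywhere on $M$:
\begin{enumerate}
\item $S\ge n(n-1)$ and $4|E|+\frac{1}{\sqrt2}|W|\le n-1$;
\item $4|E|+\frac1{\sqrt2}|W|<\frac{S}{n(n-1)}$;
\item $\sec\ge k$ and $|\Ric(T)-\lambda T|\le \frac{nk}{5}$, for some constants $k>0$ and $\lambda$;
\item $1\le\sec\le 1+\frac{2}{3\sqrt n}$.
\end{enumerate}
\end{maincor}

\begin{mainrmk}
Two examples show how much room there is for improvement.

First, give $\Sph^{n-1}\times\Sph^1$ a standard product metric with $S=n(n-1)$. Then $W=0$ and $|E|=\sqrt{n(n-1)}$, and Myers' theorem shows that \eqref{PRC} has no solution. So the coefficient $4$ in (1) cannot be lowered to $\sqrt{1-1/n}$.

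Second, let $T$ be a product of round metrics on $\Sph^p\times\Sph^q$, with $p,q\ge2$. All $\mathsf{SO}(p+1)\times\mathsf{SO}(q+1)$-invariant metrics have the same Ricci tensor, so there is no invariant solution unless $T$ is Einstein. This is the phenomenon behind the two scaling constants in \cite{BK}. The Einstein product has $c_0=r_-$. Hence Theorem \ref{thmA} becomes false if its hypothesis is relaxed to $c_0<(1+\eta)r_-$, for any $\eta>0$. When $p=q$ and $S=n(n-1)$, the Einstein product has $|W|/\sqrt2=n\sqrt{(n-1)/(n-2)}<n+1$. So in even dimensions the bound $n-1$ in (1) cannot be raised to $n+1$, if the solution is to be invariant.
\end{mainrmk}

To our knowledge, Theorem \ref{thmA} is the first existence theorem for \eqref{PRC} on closed manifolds of dimension at least four that lies outside the three settings above. Condition (1) allows sectional curvatures of both signs and a Weyl tensor of size comparable to $n$. By comparison, at a point where $S=n(n-1)$, the pinching condition in Huisken's sphere theorem \cite{Hui} requires $|W|$ to be bounded independently of $n$. Condition (2) is pointwise, and puts no restriction on the oscillation of $S$. Condition (3) gives an explicit $C^2$-neighbourhood of every Einstein metric of positive sectional curvature, for instance on the projective spaces. For Einstein metrics, the inequality $c_0<r_-$ reduces to Koiso's pointwise criterion for infinitesimal rigidity \cite{Koi}. Since $g$ inherits the symmetries of $T$, we also obtain invariant solutions in every cohomogeneity, with no monotonicity or reflection assumption.

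As in \cite{Ham84,BK}, the strategy is to find a solution when $c$ is large and then lower $c$ until the solution degenerates. The family of equations we use is
\begin{equation}\label{path}
\Ric(g)+\varepsilon g=cT,\qquad c>0,\quad\varepsilon\ge0.
\end{equation}
It is an implicit Euler step for the Ricci flow. In K\"ahler geometry it appears in Rubinstein's Ricci iteration \cite{Rub} and in the continuity method of La Nave and Tian \cite{LT}. Our second result says that, above the threshold $c_0$, the solutions can only degenerate by shrinking to a point, and that they then produce a solution of \eqref{PRC}. It applies to every metric on every closed manifold of dimension at least four.

\begin{mainthm}\label{thmB}
Let $c>\max\{c_0,0\}$. Then there is a smooth metric $g$, invariant under every isometry of $T$, such that one of the following holds:
\begin{enumerate}
\item[(i)] $\Ric(g)+g=cT$;
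\item[(ii)] $\Ric(g)=c'T$ for some $c'\in[c,r_+]$.
\end{enumerate}
In both cases, the eigenvalues of $T$ with respect to $g$ lie between $\frac35$ and $\frac{31}{20}$ times their mean at each point.
\end{mainthm}

\begin{mainrmk}
In particular, (i) is solvable for every $c>\max\{c_0,r_+,0\}$. If $M$ has no metric of positive Ricci curvature, it is solvable for every $c>\max\{c_0,0\}$. Equations of this form were solved near Ricci-parallel metrics by Delay \cite{Delay}.
\end{mainrmk}

The main difficulty is to stop $g$ from degenerating relative to $T$. Hamilton \cite{Ham84} and DeTurck and Koiso \cite{DK} observed that the identity map $(M,g)\to(M,T)$ is harmonic, and used the Bochner formula for its energy density to prove non-existence and uniqueness results. For existence one also needs a lower bound on its Jacobian, and the Bochner formula for the Jacobian contains gradient terms of both signs. We combine the two formulas, in the spirit of the second-order estimate in \cite{Yau}. The key point is Lemma \ref{gradient}: the combined gradient terms are non-negative on an explicit cone, whose size does not depend on $n$. The resulting maximum principle needs no information about the Weyl tensor of $g$.

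We do not prove uniqueness of $g$ or of $c$. We also do not know whether the pinching constant in (4) can be made independent of $n$.

In Section \ref{prelim} we fix notation and use the Bianchi identity to replace \eqref{path} by an elliptic system. Section \ref{MP} contains the maximum principle, and Section \ref{reg} the resulting compactness theorem. In Section \ref{exist} we use degree theory to prove Theorem \ref{thmB}, and then deduce Theorem \ref{thmA} and the Corollary. The analytic results that we quote are stated in Appendix \ref{app}.

\section{Preliminaries}\label{prelim}

We write $\nabla$ for the Levi-Civita connection of $T$ and $\nabla^g$ for that of $g$. The operators $\Delta$ and $\dv$ always refer to $g$.

\subsection{The curvature of $T$}
For an orthonormal frame and $x\in\R^n$, put $\mathcal K(x)=\sum_{i\neq j}K_{ij}x_ix_j$. If $\sum x_i=0$, then $\mathcal K(x)\le\rho|x|^2$.

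\begin{lemma}\label{rhobounds}
At every point,
\begin{equation}\label{rho1}
-\frac{S}{n(n-1)}\le\rho\le-\frac{S}{n(n-1)}+|E|+\frac{|W|}{\sqrt2}.
\end{equation}
If $\sec\ge k$ and $\Ric(T)\le\Lambda T$ at a point, then $\rho\le\Lambda-nk$ there.
\end{lemma}
\begin{proof}
The choice $x=(1,-1,0,\dots,0)/\sqrt2$ gives $\rho\ge-K_{12}$ for every frame, and averaging gives the lower bound. Now let $\sum x_i=0$ and $|x|=1$. Since
\[
K_{ij}=\frac S{n(n-1)}+\frac{E_{ii}+E_{jj}}{n-2}+W_{ijij},
\]
we have
\[
\mathcal K(x)=-\frac{S}{n(n-1)}-\frac2{n-2}\sum_iE_{ii}x_i^2+\sum_{i\ne j}W_{ijij}x_ix_j.
\]
The upper bound follows from $n\ge 4$, the Cauchy--Schwarz inequality, and $2\sum_{i\ne j}W_{ijij}^2\le|W|^2$. The last claim follows from
\[
\mathcal K(x)=\sum_i\Ric(T)_{ii}x_i^2-\sum_{i<j}K_{ij}(x_i-x_j)^2,\qquad \sum_{i<j}(x_i-x_j)^2=n.\qedhere
\]
\end{proof}

\subsection{Pinched metrics}
Let $g$ be a metric, and let $\mu_1,\dots,\mu_n$ be the eigenvalues of $T$ with respect to $g$. Define
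\[
m=\frac1n\sum_i\mu_i,\qquad J=\sqrt{\mu_1\cdots\mu_n},\qquad \nu_i=\frac{\mu_i}{m}=1+x_i,
\]
so that $\sum x_i=0$. The function
\[
F=\frac n2\log m-\log J=\frac12\sum_i\varphi(x_i),\qquad \varphi(s)=s-\log(1+s),
\]
is smooth and non-negative, and is unchanged when $g$ is scaled. Put $\ell=\frac12\varphi(-\frac25)$. We say that $g$ is \emph{pinched} if $F\le\ell$ on $M$.

\begin{lemma}\label{pinched}
If $g$ is pinched, then $\frac35\le\nu_i\le\frac{31}{20}$ for all $i$, and
\begin{equation}\label{Fx}
\tfrac18|x|^2\le F\le\tfrac{25}{4}\ell\,|x|^2.
\end{equation}
In particular, $|x|<1$.
\end{lemma}
\begin{proof}
The function $\varphi$ is convex, with minimum $\varphi(0)=0$, and
\[
\varphi(-\tfrac25)=0.1108\ldots<0.1117\ldots=\varphi(\tfrac{11}{20}).
\]
Hence $-\frac25\le x_i\le\frac{11}{20}$. The quotient $\varphi(s)/s^2=\int_0^1\frac{t\,dt}{1+ts}$ is decreasing in $s$. On this interval it therefore lies between $\frac14$ and $\frac{25}{4}\cdot2\ell$.
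\end{proof}

\subsection{The contracted Bianchi identity}
Let $\Gamma=\nabla-\nabla^g$. This symmetric tensor is the second fundamental form of the identity map $(M,g)\to(M,T)$. The vector field $X=-\tr_g\Gamma$ vanishes exactly when that map is harmonic. From $(\nabla^g_UT)(Y,Z)=T(\Gamma(U,Y),Z)+T(Y,\Gamma(U,Z))$ we get
\begin{equation}\label{bianchi}
\dv T-\tfrac12\,d(\tr_gT)=-T(X,\cdot).
\end{equation}
Following DeTurck \cite{DeT83}, consider the operator
\begin{equation}\label{deturck}
\mathcal R(g)=\Ric(g)-\tfrac12\mathcal L_Xg=-\tfrac12g^{ab}\nabla_a\nabla_bg+Q(g).
\end{equation}
Here $Q(g)$ is the sum of a term linear in the curvature of $T$ and a term quadratic in $\nabla g$, with coefficients depending smoothly on $g$; see \cite[Lemma 2.1]{Shi}. We will work with the elliptic system
\begin{equation}\label{gauged}
\mathcal R(g)+\varepsilon g=cT.
\end{equation}

\begin{prop}\label{equiv}
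Let $c>0$. Every solution of \eqref{path} has $X=0$ and solves \eqref{gauged}. Conversely, if $\varepsilon>0$, then every smooth solution of \eqref{gauged} solves \eqref{path}.
\end{prop}
\begin{proof}
The left side of \eqref{bianchi} vanishes if $T$ is replaced by $\Ric(g)$ or by $g$. This proves the first claim.

For the converse we adapt the usual proof that compact expanding solitons are trivial. The identity \eqref{soliton} below is a form of the evolution equation for scalar curvature in \cite{Mul}. Set
\[
h=\tfrac12\mathcal L_Xg=\Ric(g)+\varepsilon g-cT,\qquad u=\tr_gh=\dv X,
\]
and take inner products with respect to $g$. By \eqref{bianchi}, $\dv h=\frac12du+cT(X,\cdot)$. A second application of \eqref{bianchi} gives
\[
\dv\dv h=\tfrac12\Delta u+c\big(\tfrac12X(\tr_gT)-T(X,X)+\langle T,h\rangle\big).
\]
The first variation of scalar curvature in the direction $\mathcal L_Xg=2h$ is
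\[
X(\scal(g))=-2\Delta u+2\dv\dv h-2\langle\Ric(g),h\rangle.
\]
Combining these, and using $\scal(g)-c\tr_gT=u-n\varepsilon$, we find
\begin{equation}\label{soliton}
\Delta u+X(u)-2\varepsilon u+2|h|^2+2cT(X,X)=0.
\end{equation}
At a minimum of $u$ this gives $u\ge0$. Since $\int u\,dV_g=0$, we have $u\equiv0$, and then \eqref{soliton} shows that $h=0$.
\end{proof}

Two further facts will be used. If $X=0$, then $\Delta=g^{ab}\nabla_a\nabla_b$ on functions. Also, if $(g,c,\varepsilon)$ solves \eqref{path} and $a>0$, then so does $(ag,c,\varepsilon/a)$, and this rescaling replaces $m$ by $m/a$.

\section{The maximum principle}\label{MP}

In this section $g$ is a solution of \eqref{path}. We study the functions
\begin{equation}\label{Ftau}
F_\tau=\frac n2\log m-\tau\log J=\tau F-(\tau-1)\frac n2\log m.
\end{equation}
The function $F_1=F$ controls the shape of $g$, while $F_{9/8}$ controls its scale.

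\subsection{A Bochner formula}
At a given point, choose a $T$-orthonormal frame $f_i$ such that the vectors $e_i=\sqrt{\mu_i}f_i$ are $g$-orthonormal. We compute $K_{ij}$ and $E_{ij}$ in the frame $f_i$, and write
\[
\Gamma(f_i,f_j)=\sum_kC^k_{ij}f_k,\qquad \langle E,x\rangle=\sum_iE_{ii}x_i.
\]
The symmetry of $\Gamma$ and the equation $X=0$ become
\begin{equation}\label{constraint}
C^k_{ij}=C^k_{ji},\qquad\sum_i\nu_iC^k_{ii}=0.
\end{equation}

\begin{prop}\label{bochner}
We have
\begin{equation}\label{energy}
\frac{n\Delta m}{2m^2}=\sum_{i,j,k}\nu_i\nu_j(C^k_{ij})^2+c|x|^2-\mathcal K(x)-2\langle E,x\rangle+n\Big(c-\frac\varepsilon m\Big)-S
\end{equation}
and
\begin{equation}\label{main}
\frac{\Delta F_\tau}{m}=\mathcal Q_\tau+c|x|^2-\mathcal K(x)-(2-\tau)\langle E,x\rangle+(\tau-1)\Big(S-n\Big(c-\frac\varepsilon m\Big)\Big),
\end{equation}
where
\[
\mathcal Q_\tau=\sum_{i,j,k}\nu_i\nu_j(C^k_{ij})^2+\tau\sum_{i,j,k}\nu_kC^i_{kj}C^j_{ki}-\frac2n\sum_k\nu_k\Big(\sum_i\nu_iC^i_{ki}\Big)^2.
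\]
\end{prop}
\begin{proof}
Let $D$ be the differential of the identity map $(M,g)\to(M,T)$. In the frames $e_i$ and $f_i$ its matrix is $\operatorname{diag}(\sqrt{\mu_i})$, and its covariant derivative is $\Gamma$. The map is harmonic, and $\Ric(g)(e_i,e_i)=c\mu_i-\varepsilon$. The Weitzenb\"ock formula for harmonic maps \cite{EL} therefore gives
\[
(\Delta D)_{ii}=\sqrt{\mu_i}\Big(c\mu_i-\varepsilon-\sum_{j\neq i}K_{ij}\mu_j\Big).
\]
Since $nm=|D|^2$ and $J=|\det D|$, it follows that
\begin{align*}
\tfrac n2\Delta m&=\sum_{i,j,k}\mu_i\mu_j(C^k_{ij})^2+\sum_i\mu_i(c\mu_i-\varepsilon)-\sum_{i\ne j}K_{ij}\mu_i\mu_j,\\
\Delta\log J&=\tr(D^{-1}\Delta D)-\sum_k\tr\big(\Gamma(e_k,\cdot)^2\big)\\
&=n(cm-\varepsilon)-\sum_j\Ric(T)_{jj}\mu_j-\sum_{i,j,k}\mu_kC^i_{kj}C^j_{ki}.
\end{align*}
Now substitute $\mu_i=m(1+x_i)$, and use
\[
\sum_i\nu_i^2=n+|x|^2,\qquad \sum_j\Ric(T)_{jj}\nu_j=S+\langle E,x\rangle,\qquad \sum_{i\ne j}K_{ij}\nu_i\nu_j=S+2\langle E,x\rangle+\mathcal K(x).
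\]
The formula for $\Delta m$ becomes \eqref{energy}. We also have $n\,e_k(m)=2\sqrt{\mu_k}\sum_i\mu_iC^i_{ki}$, so
\[
\frac{n|dm|_g^2}{2m^3}=\frac2n\sum_k\nu_k\Big(\sum_i\nu_iC^i_{ki}\Big)^2.
\]
Inserting these expressions in
\[
\frac{\Delta F_\tau}m=\frac{n\Delta m}{2m^2}-\frac{n|dm|_g^2}{2m^3}-\tau\frac{\Delta\log J}m
\]
gives \eqref{main}.
\end{proof}

\subsection{The sign of the gradient terms}

\begin{lemma}\label{gradient}
Let $n\ge4$ and $1\le\tau\le\frac98$. Suppose that $\sum\nu_i=n$ and $\frac35\le\nu_i\le\frac{31}{20}$ for all $i$. Then $\mathcal Q_\tau\ge0$ whenever the numbers $C^k_{ij}$ satisfy \eqref{constraint}.
\end{lemma}
\begin{proof}
The variables fall into groups which are coupled neither by $\mathcal Q_\tau$ nor by \eqref{constraint}. We treat each group separately.

\emph{Three distinct indices.} For distinct $i,j,k$, put $u_i=C^i_{jk}$, $u_j=C^j_{ik}$ and $u_k=C^k_{ij}$. With sums taken over the cyclic permutations of $(i,j,k)$, these variables contribute
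\[
2\sum\nu_j\nu_ku_i^2+2\tau\sum\nu_ku_iu_j
=\sum\nu_j\nu_k\Big(2-\frac{\tau}{\nu_i}\Big)u_i^2+\tau\nu_i\nu_j\nu_k\Big(\sum\frac{u_i}{\nu_i}\Big)^2.
\]
This is non-negative because $\nu_i\ge\frac35>\frac\tau2$.

\emph{A repeated index.} Fix an index $a$, and put $N=n-1$ and
\[
\nu=\nu_a,\qquad p=C^a_{aa},\qquad y_j=C^j_{aj},\qquad z_j=\nu_jC^a_{jj}\qquad(j\ne a).
\]
From now on, sums are over $j\ne a$. By \eqref{constraint}, $\sum z_j=-\nu p$. The contribution of this group is
\[
\mathcal Q^a=\nu^2p^2+\tau\nu\Big(p^2+\sum y_j^2\Big)+\sum\big(z_j^2+2\tau z_jy_j\big)
+2\nu\sum\nu_jy_j^2-\frac{2\nu}n\Big(\nu p+\sum\nu_jy_j\Big)^2.
\]
Introduce
\[
\bar y=\frac1N\sum y_j,\qquad\tilde y=\frac1{n-\nu}\sum\nu_jy_j,\qquad B=\sum(y_j-\bar y)^2,
\]
so that $\sum y_j^2=N\bar y^2+B$. By the Cauchy--Schwarz inequality, $\sum(z_j+\tau y_j)^2\ge(\tau N\bar y-\nu p)^2/N$. Hence
\[
\sum\big(z_j^2+2\tau z_jy_j\big)\ge\frac{\nu^2p^2}N-2\tau\nu p\bar y-\tau^2B.
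\]
Since $\sum\nu_j=n-\nu$, we also have the identity
\[
\sum\nu_jy_j^2-\frac1n\Big(\nu p+\sum\nu_jy_j\Big)^2=\sum\nu_j(y_j-\tilde y)^2+\nu\Big(1-\frac\nu n\Big)(p-\tilde y)^2-\nu p^2.
\]
Together these give
\begin{equation}\label{Qa}
\begin{split}
\frac{\mathcal Q^a}{\nu}\ge{}&\tau(N-1)\bar y^2+\tau(p-\bar y)^2-\nu\frac{N-1}{N}p^2\\
&+\Big(\tau-\frac{\tau^2}{\nu}\Big)B+2\sum\nu_j(y_j-\tilde y)^2+2\nu\Big(1-\frac\nu n\Big)(p-\tilde y)^2.
\end{split}
\end{equation}

We estimate the second line of \eqref{Qa}. Note that
\[
2\sum\nu_j(y_j-\tilde y)^2\ge\tfrac65\big(B+N(\bar y-\tilde y)^2\big),\qquad
\tfrac65+\tau-\tfrac53\tau^2>0\quad\text{for }1\le\tau\le\tfrac98.
\]
So the total coefficient of $B$ is positive. We now use $n\ge4$ and the elementary inequality
\begin{equation}\label{elem}
\alpha u^2+\beta v^2\ge\frac{(u+v)^2}{\alpha^{-1}+\beta^{-1}}\qquad(\alpha,\beta>0).
\end{equation}
The second line of \eqref{Qa} is then at least
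\[
\frac{18}5(\tilde y-\bar y)^2+\frac{\nu(4-\nu)}2(p-\tilde y)^2\ge\kappa(p-\bar y)^2,\qquad\text{where}\quad\frac1\kappa=\frac5{18}+\frac2{\nu(4-\nu)}.
\]
Since $\tau\ge1$, we conclude that
\[
\frac{\mathcal Q^a}\nu\ge(N-1)\bar y^2+(1+\kappa)(p-\bar y)^2-\nu\frac{N-1}Np^2.
\]
Put $\omega=\nu/(1+\kappa)$. By \eqref{elem}, the right side is non-negative provided that
\begin{equation}\label{last}
\nu-1\le(N-1)(1-\omega).
\end{equation}
The quantity
\[
\frac1\omega=\frac1\nu+\Big(\frac{5\nu}{18}+\frac2{4-\nu}\Big)^{-1}
\]
is decreasing in $\nu$, and equals $1.447\ldots>\frac{10}7$ at $\nu=\frac{31}{20}$. Thus $\omega<\frac7{10}$. As $N\ge3$, the right side of \eqref{last} exceeds $\frac35$, while the left side is at most $\frac{11}{20}$.
\end{proof}

\subsection{Estimates for pinched solutions}

\begin{prop}\label{estimates}
Let $(g,c,\varepsilon)$ solve \eqref{path}, where $g$ is pinched and $c>c_0$. Let $q$ be a maximum point of $F_{9/8}$. Then
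\begin{gather}
\max F\le\frac{25}4\ell\,\max\Big(\frac{|E|}{c-\rho}\Big)^2<\ell,\label{est1}\\
c-\frac{\varepsilon}{m(q)}\ge r_-,\qquad c-\frac\varepsilon{\max m}\le r_+,\label{est2}\\
\log\min m\ge\log m(q)-\frac{18}n\max F.\label{est3}
\end{gather}
\end{prop}
\begin{proof}
By hypothesis, $c-\rho>\frac52|E|$ everywhere. Lemmas \ref{pinched} and \ref{gradient} show that $\mathcal Q_1\ge0$ and $\mathcal Q_{9/8}\ge0$.

At a maximum point of $F$, equation \eqref{main} with $\tau=1$ gives $(c-\rho)|x|^2\le|E||x|$. Thus $|x|\le|E|/(c-\rho)<\frac25$ there, and \eqref{est1} follows from \eqref{Fx}.

At $q$, equation \eqref{main} with $\tau=\frac98$ gives
\[
n\Big(c-\frac\varepsilon m\Big)\ge S+8(c-\rho)|x|^2-7|E||x|\ge S+|E|\big(20|x|^2-7|x|\big)\ge S-|E|.
\]
At a maximum point of $m$, we use \eqref{energy} as in \cite{DK,Ham84} to get
\[
n\Big(c-\frac\varepsilon m\Big)\le S+2|E||x|-(c-\rho)|x|^2\le S+|E|\big(2|x|-\tfrac52|x|^2\big)\le S+|E|.
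\]
This proves \eqref{est2}. Finally, \eqref{est3} holds because $F_{9/8}=\frac98F-\frac n{16}\log m$ is largest at $q$, and $F\ge0$.
\end{proof}

\section{Regularity}\label{reg}

We now show that pinched solutions are bounded in every norm, once their scale is fixed.

\begin{theorem}\label{compact}
Let $c_1\ge c_*>\max\{c_0,0\}$. Let $\mathcal M$ be the set of solutions $(g,c,\varepsilon)$ of \eqref{path} such that $g$ is pinched, $c\in[c_*,c_1]$ and $\min m=1$. Then $\mathcal M$ is compact in the smooth topology.
\end{theorem}

The proof takes two lemmas. In this section, $C$ denotes constants that depend only on $(M,T)$, $c_*$ and $c_1$.

\begin{lemma}\label{C0}
On $\mathcal M$ we have $\varepsilon\le C$ and $C^{-1}T\le g\le CT$.
\end{lemma}
\begin{proof}
By \eqref{est3}, $m(q)\le C$. By \eqref{est2}, $\varepsilon\le(c-r_-)m(q)\le C$. Since $g$ is pinched and $m\geq1$, it remains to bound $m$ from above.

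Consider the operator $L=m^{-1}\Delta=m^{-1}g^{ab}\nabla_a\nabla_b$. With respect to $T$, its coefficients have eigenvalues $\nu_i\in[\frac35,\frac{31}{20}]$. Put $v=F_{9/8}(q)-F_{9/8}\ge0$. From \eqref{energy}, \eqref{main} and Lemma \ref{gradient},
\[
Lm\ge-Cm,\qquad Lv\le C.
\]
Theorem \ref{KS} now gives $\max m\le C\int m\,dV_T$ and $\int v^s\,dV_T\le C$, for a fixed $s>0$.

The first inequality shows that the set $\{m\ge\delta\max m\}$ has $T$-volume at least $\delta$, for a fixed $\delta>0$. The second shows that this set contains a point $y$ with $v(y)\le C$. By \eqref{Ftau},
\[
\frac n{16}\log\frac{m(y)}{m(q)}\le v(y)+\frac98\ell\le C.
\]
Hence $\max m\le\delta^{-1}m(y)\le C$.
\end{proof}

\begin{lemma}\label{C1}
On $\mathcal M$ we have $|\nabla g|_T\le C$.
\end{lemma}
\begin{proof}
Suppose instead that $(g_k,c_k,\varepsilon_k)\in\mathcal M$ and that $\lambda_k=\max|\nabla g_k|_T\to\infty$, the maximum being attained at $p_k$. Identify $T_{p_k}M$ isometrically with $\R^n$, and use the exponential map of $T$ to define
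\[
\psi_k(y)=\exp_{p_k}(y/\lambda_k),\qquad\tilde g_k=\lambda_k^2\psi_k^*g_k,\qquad\tilde T_k=\lambda_k^2\psi_k^*T.
\]
Then $\tilde T_k$ converges smoothly on compact sets to the Euclidean metric. By Lemma \ref{C0}, $C^{-1}\tilde T_k\le\tilde g_k\le C\tilde T_k$. With respect to $\tilde T_k$, the first derivative of $\tilde g_k$ has norm at most $1$, with equality at the origin.

By Proposition \ref{equiv}, $\mathcal R(\tilde g_k)=\lambda_k^{-2}(c_k\tilde T_k-\varepsilon_k\tilde g_k)$, where $\mathcal R$ is now formed using $\tilde T_k$. In this system the leading coefficients are uniformly elliptic and Lipschitz, and the remaining terms are bounded. Interior $L^p$ and Schauder estimates give a subsequence converging smoothly on compact sets to a metric $g_\infty$ on $\R^n$. The limit has the following properties:
\begin{itemize}
\item it is uniformly equivalent to the Euclidean metric, and hence complete;
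\item it is Ricci-flat;
\item the coordinate functions $y^1,\dots,y^n$ are $g_\infty$-harmonic, because $X=0$ for every $k$;
\item $|\partial g_\infty|=1$ at the origin.
\end{itemize}
The functions $1,y^1,\dots,y^n$ are linearly independent harmonic functions of at most linear growth. By Theorem \ref{CCM}, $g_\infty$ is isometric to Euclidean space. On Euclidean space such functions are affine, so each $dy^a$ is $g_\infty$-parallel. Thus the coefficients $g_\infty^{ab}=g_\infty(dy^a,dy^b)$ are constant, which contradicts the last property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
By Lemmas \ref{C0} and \ref{C1}, we may apply the $L^p$ and Schauder estimates to \eqref{gauged}. They bound $g$ in $C^k$ for every $k$, uniformly on $\mathcal M$. The metrics are uniformly positive, and the conditions defining $\mathcal M$ are closed.
\end{proof}

\section{Existence}\label{exist}

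\subsection{A fixed point problem}
Let $\mathcal X$ be the Banach space of $C^{1,1/2}$ symmetric $(0,2)$-tensor fields that are invariant under all isometries of $T$. For a positive-definite $g\in\mathcal X$, $c>0$ and $\sigma\in[0,1]$, define $\Phi_{c,\sigma}(g)$ to be the solution $k$ of the linear system
\[
-\tfrac12g^{ab}\nabla_a\nabla_bk+ck=cT-\sigma Q(g).
\]
The operator on the left has index zero, since it is homotopic through elliptic operators to the one with $g=T$. It is injective, by the maximum principle applied to $|k|_T^2$. So $k$ exists, is unique, and belongs to $C^{2,1/2}\cap\mathcal X$. By the Schauder estimates, $\Phi$ is continuous and compact when $c$ lies in a compact interval and $g$ lies in a bounded set of uniformly positive metrics.

Fixed points of $\Phi_{c,\sigma}$ are smooth by elliptic regularity. By Proposition \ref{equiv}, the fixed points of $\Phi_{c,1}$ are exactly the invariant solutions of
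\begin{equation}\label{cc}
\Ric(g)+cg=cT.
\end{equation}
We count them in the bounded open sets
\[
\mathcal U_\Lambda=\big\{g\in\mathcal X:\ g>\Lambda^{-1}T,\ \ \|g\|_{\mathcal X}<\Lambda,\ \ F<\ell\big\}.
\]

\subsection{The degree for large $c$}

\begin{prop}\label{large}
For each sufficiently large $c$, we have $\deg(I-\Phi_{c,1},\mathcal U_\Lambda,0)=1$ for all sufficiently large $\Lambda$.
\end{prop}
\begin{proof}
In this proof, norms refer to $T$, and $C$ depends only on $(M,T)$. Let $\eta>0$ be small. In particular, we require that $|g-T|\le\eta$ imply $F<\ell$.

Suppose that $g=T+h$ is a fixed point of $\Phi_{c,\sigma}$ with $|h|\le\eta$. Then
\begin{equation}\label{heq}
\tfrac12g^{ab}\nabla_a\nabla_bh=ch+\sigma Q(g),\qquad|Q(g)|\le C(1+|\nabla h|^2).
\end{equation}
If $\eta$ is small, it follows that
\[
\tfrac14g^{ab}\nabla_a\nabla_b|h|^2\ge\big(\tfrac14-C\eta\big)|\nabla h|^2+c|h|^2-C|h|\ge c|h|^2-C|h|.
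\]
Hence $|h|\le C/c$, which is less than $\eta$ when $c$ is large.

Next, fix $p>2n$. We apply the $L^p$ estimate for the Laplacian of $T$ to \eqref{heq}, and use the interpolation inequality $\|\nabla h\|_{L^{2p}}^2\le C\|h\|_{L^\infty}\|\nabla^2h\|_{L^p}$ of \cite[Section 12]{Ham82}. This yields
\[
\|h\|_{W^{2,p}}\le C\eta\|h\|_{W^{2,p}}+C(1+c).
\]
Fix $\eta$ with $C\eta\le\frac12$. Then $h$ is bounded in $W^{2,p}$, and so in $\mathcal X$, independently of $\sigma$.

Therefore, for large $c$ and then large $\Lambda$, no map $\Phi_{c,\sigma}$ has a fixed point on the boundary of
\[
\mathcal V=\{g\in\mathcal U_\Lambda:|g-T|<\eta\}.
\]
Since $\Phi_{c,0}$ is the constant map with value $T\in\mathcal V$, Theorem \ref{LS} gives $\deg(I-\Phi_{c,1},\mathcal V,0)=1$.

It remains to show that, for large $c$, every pinched solution of \eqref{cc} satisfies $|g-T|<\eta$. Apply Proposition \ref{estimates} with $\varepsilon=c$. By \eqref{est1} and \eqref{Fx}, $F\le Cc^{-2}$ and $|x|\le Cc^{-1}$. By \eqref{est2},
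\[
\frac1{m(q)}\le1-\frac{r_-}c,\qquad\frac1{\max m}\ge1-\frac{r_+}c.
\]
Together with \eqref{est3}, these show that $|\mu_i-1|\le C/c$ for all $i$. The proposition follows by excision.
\end{proof}

\subsection{Lowering $c$}
We prove the following slightly more precise form of Theorem \ref{thmB}.

\begin{theorem}\label{precise}
Let $c_*>\max\{c_0,0\}$. Then there is a pinched invariant metric $g$ which either solves \eqref{cc} with $c=c_*$, or solves $\Ric(g)=cT$ for some $c\in[c_*,r_+]$.
\end{theorem}
\begin{proof}
Assume that the second alternative fails. By \eqref{est2}, there is then no pinched invariant solution of $\Ric(g)=cT$ for any $c\ge c_*$. Choose $c_1\ge c_*$ large enough for Proposition \ref{large}.

Let $g$ be a pinched invariant solution of \eqref{cc} with $c\in[c_*,c_1]$, and put $a=\min m$. Then $(ag,c,c/a)$ belongs to the compact set $\mathcal M$ of Theorem \ref{compact}. In particular, $c/a$ is bounded above. It is also bounded away from zero. Otherwise a sequence of these triples would converge to an invariant element of $\mathcal M$ with $\varepsilon=0$, contrary to our assumption.

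So $a$ stays in a compact subset of $(0,\infty)$, and the metrics $g$ are uniformly positive and bounded in $\mathcal X$. By \eqref{est1}, they satisfy $F<\ell$. Hence, for large $\Lambda$, the map $\Phi_{c,1}$ has no fixed point on $\partial\mathcal U_\Lambda$ for any $c\in[c_*,c_1]$. By homotopy invariance and Proposition \ref{large},
\[
\deg(I-\Phi_{c_*,1},\mathcal U_\Lambda,0)=\deg(I-\Phi_{c_1,1},\mathcal U_\Lambda,0)=1.
\]
Thus $\Phi_{c_*,1}$ has a fixed point in $\mathcal U_\Lambda$, which is the first alternative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Apply Theorem \ref{precise} with $c_*=c$. If $g$ solves \eqref{cc}, then the metric $cg$ satisfies (i). Otherwise (ii) holds. The eigenvalue bounds come from Lemma \ref{pinched}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
At a point where $S-|E|=nr_-$, the hypothesis and \eqref{rho1} give
\[
r_->\rho+\tfrac52|E|\ge-\frac{nr_-+|E|}{n(n-1)}+\tfrac52|E|\ge-\frac{r_-}{n-1}.
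\]
So $r_->0$, and we may apply Theorem \ref{precise} with $c_*=r_-$. A pinched solution of \eqref{cc} with $c=r_-$ would violate the first inequality in \eqref{est2}, because $\varepsilon=c>0$. Hence the second alternative holds. The eigenvalues of $\Ric(g)$ are $c\mu_i$, so Lemma \ref{pinched} gives the last claim.
\end{proof}

\begin{proof}[Proof of the Corollary]
We check that $c_0<r_-$ in each case, using Lemma \ref{rhobounds}.

(1) Here $|E|<\frac n4$, so $r_->n-\frac54$. On the other hand, $\rho+\frac52|E|\le-1+\frac72|E|+\frac1{\sqrt2}|W|\le n-2$.

(2) Here $\rho+\frac52|E|<0$ and $S>|E|$ everywhere, so $c_0<0<r_-$.

(3) Put $d=nk/5$. Then $|E|\le d$ and $S\ge n\lambda-\sqrt n\,d$, so $r_-\ge\lambda-\frac34d$. Also $\rho\le\lambda+d-nk=\lambda-4d$, so $c_0\le\lambda-\frac32d$.

(4) Put $\delta=\frac2{3\sqrt n}$. The Ricci eigenvalues lie in $[n-1,(n-1)(1+\delta)]$. Hence $|E|\le\frac12\sqrt n(n-1)\delta=\frac{n-1}3$ and $\rho\le(n-1)\delta-1$. It follows that $r_->n-\frac43$, while
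\[
c_0\le n-2+\frac{n-1}6\Big(\frac4{\sqrt n}-1\Big)\le n-2+\frac16\max\{0,4\sqrt n-n\}\le n-\frac43.\qedhere
\]
\end{proof}

\appendix
\section{Results from analysis}\label{app}

The first result consists of the local maximum principle and the weak Harnack inequality \cite[Theorems 9.20 and 9.22]{GT}, applied on a finite cover of $M$ by coordinate balls. For (ii), one starts from a ball containing a zero of $u$ and passes along chains of overlapping balls.

\begin{theorem}\label{KS}
Let $L=a^{ij}\nabla_i\nabla_j$ be an operator on the closed connected manifold $(M,T)$, with continuous coefficients whose eigenvalues lie in $[\frac12,2]$. Let $A>0$. There are constants $s,C>0$, depending only on $(M,T)$ and $A$, such that for every smooth $u\ge0$:
\begin{enumerate}
\item[(i)] if $Lu\ge-Au$, then $\max u\le C\int u\,dV_T$;
\item[(ii)] if $Lu\le A$ and $\min u=0$, then $\int u^s\,dV_T\le C$.
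\end{enumerate}
\end{theorem}

The second is due to Cheeger, Colding and Minicozzi \cite{CCM}.

\begin{theorem}\label{CCM}
Suppose a complete $n$-manifold of non-negative Ricci curvature carries $n+1$ linearly independent harmonic functions of at most linear growth. Then it is isometric to $\R^n$.
\end{theorem}

Finally, let $\mathcal U$ be a bounded open subset of a Banach space, and let $\Phi$ be a compact map on $\overline{\mathcal U}$ with no fixed point on $\partial\mathcal U$. Then the Leray--Schauder degree $\deg(I-\Phi,\mathcal U,0)$ is defined; see \cite[Section 8]{Dei}.

\begin{theorem}\label{LS}
If the degree is non-zero, then $\Phi$ has a fixed point in $\mathcal U$. The degree is $1$ if $\Phi$ is constant with value in $\mathcal U$. It is unchanged by compact homotopies with no fixed points on $\partial\mathcal U$, and by replacing $\mathcal U$ with an open subset containing all the fixed points.
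\end{theorem}

\begin{thebibliography}{99}
\bibitem{BH} T. Buttsworth and M. Hallgren, \emph{Local stability of Einstein metrics under the Ricci iteration}, arXiv:1907.10222.
\bibitem{BK} T. Buttsworth and A. M. Krishnan, \emph{Prescribing Ricci curvature on a product of spheres}, arXiv:2010.05118.
\bibitem{BP} T. Buttsworth and A. Pulemotov, \emph{The prescribed Ricci curvature problem for homogeneous metrics}, arXiv:1911.08214.
\bibitem{CCM} J. Cheeger, T. H. Colding and W. P. Minicozzi II, \emph{Linear growth harmonic functions on complete manifolds with nonnegative Ricci curvature}, Geom. Funct. Anal. 5 (1995), 948--954.
\bibitem{Dei} K. Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.
\bibitem{Delanoe} Ph. Delano\"e, \emph{Local solvability of elliptic, and curvature, equations on compact manifolds}, J. Reine Angew. Math. 558 (2003).
\bibitem{Delay} E. Delay, \emph{Inversion d'op\'erateurs de courbures au voisinage d'une m\'etrique Ricci parall\`ele}, Ann. Inst. Fourier 67 (2017).
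\bibitem{DeT81} D. DeTurck, \emph{Existence of metrics with prescribed Ricci curvature: local theory}, Invent. Math. 65 (1981), 179--207.
\bibitem{DeT83} D. DeTurck, \emph{Deforming metrics in the direction of their Ricci tensors}, J. Differential Geom. 18 (1983), 157--162.
\bibitem{DeT85} D. DeTurck, \emph{Prescribing positive Ricci curvature on compact manifolds}, Rend. Sem. Mat. Univ. Politec. Torino 43 (1985), 357--369.
\bibitem{DK} D. DeTurck and N. Koiso, \emph{Uniqueness and non-existence of metrics with prescribed Ricci curvature}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 351--359.
\bibitem{EL} J. Eells and L. Lemaire, \emph{Selected Topics in Harmonic Maps}, CBMS Regional Conf. Ser. Math. 50, Amer. Math. Soc., 1983.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{Ham82} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.
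\bibitem{Ham84} R. S. Hamilton, \emph{The Ricci curvature equation}, in Seminar on Nonlinear Partial Differential Equations, MSRI Publ. 2, Springer, 1984, 47--72.
\bibitem{Hui} G. Huisken, \emph{Ricci deformation of the metric on a Riemannian manifold}, J. Differential Geom. 21 (1985), 47--62.
\bibitem{Koi} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978), 419--433.
\bibitem{LT} G. La Nave and G. Tian, \emph{A continuity method to construct canonical metrics}, Math. Ann. 365 (2016), 911--921.
\bibitem{Mul} R. M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 101--142.
\bibitem{Pul} A. Pulemotov, \emph{Metrics with prescribed Ricci curvature on homogeneous spaces}, arXiv:1504.01498.
\bibitem{Rub} Y. A. Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008), 1526--1565.
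\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989), 223--301.
\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.
\end{thebibliography}

\end{document}
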